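\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\val}{\mathfrak{v}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
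\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\supp}{supp}

\title{Cusps, Loops, and the Nagata--Biran--Szemberg Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an ample divisor with $H^2=h$ on a smooth projective surface. We prove that the Seshadri constant of $H$ at $r$ very general points equals $\sqrt{h/r}$ for all $r\geq\max\{4h,9\}$. If $h\geq6$ and the surface is not covered by curves of degree one, this holds for all $r\geq h$. No section of $H$ is assumed to exist: a cuspidal valuation takes the place of a nodal curve and specializes the surface to a cone over an elliptic curve. Together with a result on curves of bad reduction, this proves the Nagata--Biran--Szemberg conjecture with its predicted threshold, except for at most eight points in degree at most five, and for scrolls over curves whose Jacobians have potentially good reduction everywhere.
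\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How singular can a curve of given degree be at $r$ very general points of a surface? For the plane, Nagata \cite{Nag59} predicted that the multiplicities of a curve of degree $d$ add up to less than $d\sqrt r$ once $r\geq10$. On other surfaces the question is best phrased with Seshadri constants.

Let $X$ be a smooth projective connected surface over an uncountable algebraically closed field $\KK$ of characteristic zero. Let $H$ be an ample divisor and put $h=H^2$. For a tuple $\pp$ of $r$ distinct points, let $E$ be the sum of the exceptional curves on the blow-up at $\pp$. The \emph{Seshadri constant} $\varepsilon(X,H;\pp)$ is the largest $\lambda$ for which $H-\lambda E$ is nef. Nef classes have nonnegative square, so $\varepsilon(X,H;\pp)\leq\sqrt{h/r}$.

\begin{definition}
The pair $(X,H)$ is \emph{maximal at $r$} if $\varepsilon(X,H;\pp)=\sqrt{h/r}$ for very general $\pp$.
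\end{definition}

Biran's theorem on symplectic packings \cite{Bir99} led to the following prediction \cite[Conj.~2.1]{SS04}.

\begin{conjecture}[Nagata--Biran--Szemberg]\label{con:NBS}
If $|\nu H|$ contains a smooth connected curve $B$ of positive genus, then $(X,H)$ is maximal at every $r\geq\nu^2h$.
\end{conjecture}

OpenAI recently proved Nagata's conjecture \cite{OAIa}, and showed that every polarized surface is maximal at all large $r$ \cite{OAIb}. Bruce \cite[Thm.~A]{Bru26} obtained the threshold $\nu^2h$ when $|\nu H|$ contains an integral curve whose only singularity is a node that is not a basepoint. She deduced the threshold $4k^2h$ when $kH$ is very ample and $(X,kH)\ne(\PP^2,\cO(1))$; see also \cite{LU26}. Ito \cite{Ito26} allows any integral curve with a node, in any characteristic. In characteristic zero he only needs $kH$ to be basepoint free for the bound $4k^2h$, and he reaches the threshold $h$ for very ample $H$ outside a list of pairs that includes the scrolls. In each of these general results the threshold is governed by the first multiple of $H$ that has suitable sections. Our aim is to remove this dependence.

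\subsection{Main Results}

We say that $(X,H)$ is \emph{covered by curves of degree one} if every point of $X$ lies on a curve $C$ with $H\cdot C=1$. Such curves form a proper family, so otherwise a general point lies on none.

\begin{theoremalpha}\label{thm:A}
Suppose that $(X,H)$ is not covered by curves of degree one. If $h\geq6$, then $(X,H)$ is maximal at every $r\geq h$. If $h=1,2,3,4,5$, then it is maximal at every $r\geq9,8,7,9,8$, respectively.
\end{theoremalpha}

Thus for $h\geq 6$ these surfaces attain the smallest threshold that Conjecture~\ref{con:NBS} could predict, even when $|H|$ is empty. For example, a surface with $K_X$ ample and $K_X^2\geq6$ is maximal for $K_X$ at every $r\geq K_X^2$. Indeed, a moving curve of degree one would have square zero by the Hodge index theorem, contradicting adjunction.

The hypothesis on curves of degree one is necessary. A rational normal scroll of degree $h$ has a hyperplane section through any $h+1$ points, so it is not maximal at $h+1$. Some lower bound on $h$ is also needed for the threshold $h$, since the Veronese surface has $h=4$ and is not maximal at $8$. With no hypothesis at all we have the following.

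\begin{theoremalpha}\label{thm:B}
Every pair $(X,H)$ is maximal at every $r\geq4h$ if $h\geq2$, and at every $r\geq9$ if $h=1$.
\end{theoremalpha}

This removes the factor $k^2$ from \cite[Thm.~B]{Bru26}. It is sharp for $h=1$ and $h=2$, as eight points on $\PP^2$ and seven points on $\PP^1\times\PP^1$ show.

The third result uses the curve $B$ itself. Given a non-archimedean absolute value on $\KK$, the dual graph of a semistable model of $B$ over the completion has a well-defined first Betti number $\beta$. We then say that $B$ \emph{has a reduction with $\beta$ loops}. Here $\beta=0$ exactly when the Jacobian has good reduction at that absolute value. If this happens for all absolute values, we say that the Jacobian has \emph{potentially good reduction everywhere}.

\begin{theoremalpha}\label{thm:C}
Let $B\in|\nu H|$ be a smooth connected curve having a reduction with $\beta\geq1$ loops, and assume $\nu^2h\,\beta\geq3(\beta-1)$. Then $(X,H)$ is maximal at every $r\geq\nu^2h$.
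\end{theoremalpha}

The inequality is automatic if $\beta=1$ or $\nu^2h\geq3$. Absolute values extend from subfields to $\KK$. Hence the theorem applies when $B$ is very general in moduli, by using the boundary divisor of irreducible nodal curves, and when $B$ is elliptic with $j$-invariant not an algebraic integer. It also applies to the theta divisor of any genus two Jacobian that does not have potentially good reduction everywhere. The curve $B$ need not move in $X$.

\begin{corollaryalpha}\label{cor:D}
In the setting of Conjecture~\ref{con:NBS}, let $r\geq\nu^2h$. Then $(X,H)$ is maximal at $r$, except possibly in the following two cases:
\begin{enumerate}
\item $\nu^2h\leq5$ and $r\leq8$;
\item $\nu=1$, $h<r<4h$, the surface $X$ is a $\PP^1$-bundle over $B$ with fibers of degree one, and the Jacobian of $B$ has potentially good reduction everywhere.
\end{enumerate}
In particular, the conjecture holds whenever $\nu\geq3$, whenever $\nu=2$ and $h\geq2$, and whenever $\nu^2h\geq6$ and $X$ is not a $\PP^1$-bundle.
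\end{corollaryalpha}

We do not settle cases (1) and (2), so we fall short of the full conjecture.

\subsection{Approach of the Proof}

The proof of Theorem~\ref{thm:A} for $h\geq7$ has three steps.

\subsubsection{From Integrality to a Cuspidal Valuation}
Suppose $|H|$ contained an integral curve with a cusp. Any other integral curve $C$ would meet it at the cusp with multiplicity at most $H\cdot C$. Such a member need not exist, but a valuation satisfying the same inequality does. We construct formal coordinates $x,y$ at a very general point and a valuation $\val$ such that $x$, $y$, $y^2-x^3$ have values at least $2$, $3$, $h$, while $\val(C)\leq H\cdot C$ for all curves $C$. It is built one infinitely near point at a time, using the differentiation argument of Ein and Lazarsfeld.

\subsubsection{From the Cusp to an Elliptic Cone}
The degeneration defined by $\val$ is a cone over a cuspidal cubic, whose normalization has genus zero. We therefore smooth the cusp while degenerating, and expand sections in powers of $y^2-x^3-a_4s^4x-a_6s^6$. The bound on $\val$ at $s=0$ still controls the limit. The limit now lies on the cone of degree $h$ over the elliptic curve $y^2=x^3+a_4x+a_6$, and we may choose this curve freely.

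\subsubsection{From the Cone to a Torus}
We choose an elliptic curve whose reduction has a loop. Restricting to an annulus on the loop turns sections into Laurent polynomials supported in a triangle. Moving the annulus shears the triangle, and for the right shear an elementary interpolation estimate is sharp.

\subsection{Relation to Prior Work}

The third step is due to OpenAI \cite{OAIa}; see Tevelev's account \cite{Tev26}. We follow Bruce's tropical version of it \cite[\S\S~2--5]{Bru26}, which treats dual graphs that are cycles. She suggested in \cite[\S~1.3]{Bru26} that harmonic functions might handle other graphs, provided the shear can be controlled. Section~\ref{sec:cones} carries this out, and Foster's theorem supplies the control. Proposition~\ref{prop:monomial} uses a cubic in a weighted plane; it is a variant of steps in \cite{Ito26,LU26,Rol26}.

The first step adapts the arguments of Ein--Lazarsfeld \cite{EL93} and Xu \cite{Xu95}. Combining them with integrality and the Hodge index theorem goes back to \cite{EL93,Kuc96,Ste98}. The valuations that we obtain are minimal in the sense of \cite{DHKRS17}; for constructions of minimal valuations of the plane see \cite{GMM16}. Rollenske \cite{Rol26} and Cao \cite{Cao26} transport minimal valuations along finite covers, and obtain maximality for few points on very general members of particular families.

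The smoothing in the second step is the standard negative weight deformation of a cusp \cite{Pin74}. The main new point here is that it can be applied to a valuation instead of an actual curve, and that a suitable valuation exists under the hypotheses of Theorem~\ref{thm:A}.

\subsection*{Conventions}
A curve on a surface is a nonzero effective divisor. The valuation of a curve or of a section is that of a local equation. We use the same letter for $H$ and its pullbacks. For an $\RR$-divisor $D$ on a smooth projective variety, $L(D)$ consists of zero and the rational functions $g$ with $\dv(g)+D\geq0$.

\section{Specialization of Linear Series}\label{sec:specialization}

In this section we define the invariant to be bounded, and show that it can only increase under specialization.

\begin{definition}
Let $V\neq0$ be a finite-dimensional space of rational functions, or of sections of a line bundle, on an integral surface $S$ over $\KK$. Let $\mu_r(V)$ be the largest $m$ such that, for $r$ general points of $S$, some nonzero element of $V$ has multiplicity at least $m$ at each of them. Set $\mu_r(0)=0$.
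\end{definition}

This number is unchanged by shrinking $S$, and $\mu_r(V)\leq\mu_r(V')$ if $V\subset V'$. Suppose that $S$ is smooth and $V\neq0$ consists of regular functions. Taking jets at $r$ points defines a map of vector bundles on $S^r$. If it fails to be injective at a general point, then its maximal minors vanish identically. This gives the following property.
\begin{quote}
$(*)$ For any field $K\supset\KK$ and any $q_1,\dots,q_r\in S(K)$, some nonzero $F\in V\otimes K$ has multiplicity at least $\mu_r(V)$ at every $q_i$.
\end{quote}

The next lemma is standard; compare \cite[Lem.~6.1]{Bru26}.

\begin{lemma}\label{lem:nef}
If $\mu_r(H^0(X,dH))\leq d\sqrt{h/r}$ for all sufficiently divisible $d$, then $(X,H)$ is maximal at $r$.
\end{lemma}

\begin{proof}
Put $\lambda=\sqrt{h/r}$. For very general $\pp$ and all such $d$, no divisor $dH-mE$ with $m>d\lambda$ is linearly equivalent to an effective one. Suppose $(H-\lambda E)\cdot C<0$ for a curve $C$ on the blow-up. For small rational $t>0$, the class $H-\lambda E-tC$ has positive square and meets $H$ positively. This remains true when $\lambda$ is replaced by a slightly larger rational number $\lambda'$. By Riemann--Roch a multiple of $H-\lambda'E-tC$ is effective. Hence so is a multiple of $H-\lambda'E$, a contradiction.
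\end{proof}

For the rest of this section let $R=\KK[[s]]$ and $K=\KK((s))$.

\begin{lemma}\label{lem:reduction}
Let $S$ be a smooth affine integral surface over $\KK$. Let $A$ be a smooth $R$-algebra such that $U=\Spec(A/sA)$ is an integral surface, and let $\widehat A$ be its $s$-adic completion. Let $\varphi:\cO(S)\to\widehat A$ be a $\KK$-algebra homomorphism, and let $V\subset\cO(S)$ and $W\subset\cO(U)$ be finite-dimensional. Suppose that every nonzero $F\in V\otimes K$ has a scalar multiple whose image under $\varphi$ lies in $\widehat A$ and reduces modulo $s$ to a nonzero element of $W$. Then $\mu_r(V)\leq\mu_r(W)$.
\end{lemma}

\begin{proof}
Assume $V\ne0$ and choose $r$ general points of $U$. By smoothness, the completion of $A$ at the $i$-th point is $R[[\xi,\eta]]$. We obtain a map $\varphi_i:\cO(S)\otimes K\to K[[\xi,\eta]]$, and setting $\xi=\eta=0$ defines a point $q_i\in S(K)$. Take $F$ as in $(*)$ and scale it as in the hypothesis. Since $\varphi_i$ sends the ideal of $q_i$ into $(\xi,\eta)$, the series $\varphi_i(F)\in R[[\xi,\eta]]$ has no terms of degree less than $\mu_r(V)$. The same then holds modulo $s$. So the reduction of $\varphi(F)$ has multiplicity at least $\mu_r(V)$ at the chosen points.
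\end{proof}

A first consequence is deformation to the normal cone, as in \cite[\S~2]{Bru26}.

\begin{lemma}\label{lem:normal}
Let $B$ be an integral curve on a smooth integral surface $S$, and let $z$ be a rational function vanishing to order one along $B$. Let $V\subset\cO_{S,B}$ be finite-dimensional. For $f\in V$ of order $j$ along $B$, put
\[
\inn(f)=(f/z^j)|_B\cdot w^j\in\KK(B)[w].
\]
If a finite-dimensional space $W\subset\KK(B)[w]$ contains every $\inn(f)$, then $\mu_r(V)\leq\mu_r(W)$.
\end{lemma}

\begin{proof}
Shrink $S$ so that it is affine, $B$ is smooth with ideal $(z)$, and $V$ and $W$ consist of regular functions. The $R$-algebra $A=(\cO(S)\otimes R)[w]/(z-sw)$ is smooth with special fiber $B\times\AA^1$. Choose a basis $f_i$ of $V$ adapted to the filtration by order along $B$, and let $j_i$ be the order of $f_i$. The elements $s^{-j_i}f_i=w^{j_i}(f_i/z^{j_i})$ of $A$ reduce to the linearly independent elements $\inn(f_i)$. Every nonzero element of $V\otimes K$ is proportional to an $R$-linear combination of them in which some coefficient is a unit. Now apply Lemma~\ref{lem:reduction}.
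\end{proof}

\section{Cones over Curves with Loops}\label{sec:cones}

Let $B$ be a smooth projective connected curve over $\KK$, and let $D$ be an $\RR$-divisor on $B$ of degree $b\geq1$. For real $n\geq0$ define
\[
W_n(B,D)=\bigoplus_{0\leq j\leq n}L\big((n-j)D\big)\,w^j\subset\KK(B)[w].
\]
These are the linear series on the cone over $(B,D)$. The goal of this section is the following bound.

\begin{theorem}\label{thm:cone}
Suppose that $B$ has a reduction with $\beta\geq1$ loops, and that either
\begin{enumerate}
\item $D$ has integer coefficients and $b\beta\geq3(\beta-1)$, or
\item $D$ is supported at one point and $\beta=1$.
\end{enumerate}
Then $\mu_r(W_n(B,D))\leq n\sqrt{b/r}$ for every $n\geq0$ and every integer $r\geq b$.
\end{theorem}

\subsection{Interpolation on a Torus}

The residue field may have positive characteristic, so we give a form of the row argument of \cite{OAIa,Bru26} that works over any field.

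\begin{lemma}\label{lem:torus}
Let $\alpha>0$ and $k_0\in\RR$, and put $\kappa=\alpha+b$. Let $f$ be a nonzero Laurent polynomial over a field, all of whose monomials $u^jv^k$ satisfy
\[
j\geq0,\qquad \alpha(n-j)\leq k-k_0\leq\kappa(n-j).
\]
If $f$ has multiplicity at least $m$ at $r$ distinct points $(1,\xi_i)$ with $\xi_i\neq0$, then $m\leq n\max\{\kappa/r,\,b/\kappa\}$.
\end{lemma}

\begin{proof}
Write $f=(u-1)^pg$ with $g(1,v)\neq0$. Let $k_1\leq k_2$ be the extreme exponents of $g(1,v)$. This polynomial vanishes to order at least $m-p$ at each $\xi_i$, so $k_2-k_1\geq r(m-p)$.

The coefficients of $v^{k_1}$ and $v^{k_2}$ in $f$ are nonzero multiples of $(u-1)^p$. Each therefore involves two powers $u^j$ and $u^{j'}$ with $j\geq0$ and $j'\geq j+p$. For $k_2$ this gives $k_2-k_0\leq\kappa(n-p)$. For $k_1$ it gives
\[
\alpha(n-j)\leq k_1-k_0\leq\kappa(n-j-p),
\]
whence $b(n-j)\geq\kappa p$. Thus $p\leq bn/\kappa$ and $k_1-k_0\geq\alpha\kappa p/b$. Combining these estimates,
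\[
m\leq p+\frac1r\Big(\kappa n-\frac{\kappa^2}{b}\,p\Big).
\]
The right side is affine in $p$. It equals $\kappa n/r$ at $p=0$ and $bn/\kappa$ at $p=bn/\kappa$.
\end{proof}

\subsection{Harmonic Moments and Support Bounds}

Fix the absolute value given in Theorem~\ref{thm:cone}. Let $K$ now denote the completion of $\KK$, which is algebraically closed. Let $\Gamma$ be a skeleton of the Berkovich curve $B_K^{\mathrm{an}}$, with retraction $\tau$. It is a connected metric graph of first Betti number $\beta$. For a continuous piecewise linear function $\phi$ on a metric graph, let $\Delta\phi(y)$ be minus the sum of the outgoing slopes at $y$. We use two facts from \cite{BPR13}.
\begin{itemize}
\item The preimage under $\tau$ of an open edge is an open annulus. If $v$ is a coordinate on it, then $-\log|v|$ is an arc length parameter on the edge.
\item For a nonzero rational function $g$, the restriction $\phi_g$ of $-\log|g|$ to $\Gamma$ is continuous and piecewise linear, and $\Delta\phi_g=\tau_*\dv(g)$. This follows from the slope formula \cite[Thm.~5.15]{BPR13}.
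\end{itemize}

Call $x\in\Gamma$ \emph{admissible} if it is a point of type 2 in the interior of an edge, $\Gamma\setminus\{x\}$ is connected, and $x\notin\tau(\supp D)$. Orient the edge. Choose $v$ so that $|v|=1$ at $x$ and $-\log|v|$ increases in the positive direction. Cutting $\Gamma$ at $x$ gives a connected graph $\Gamma_x$ with two new endpoints, $x^+$ on the positive side and $x^-$ on the negative side. Let $\eta_x$ be the function on $\Gamma_x$ with $\eta_x(x^+)=1$ and $\eta_x(x^-)=0$ that is harmonic elsewhere. By the maximum principle, $0\leq\eta_x\leq1$. Define the \emph{harmonic moment}
\[
a(x)=-\sum_{y}\eta_x(y)\,(\tau_*D)(y).
\]
For a cycle, this is Bruce's tropical moment.

\begin{lemma}\label{lem:support}
Let $x$ be admissible, let $t\geq0$, and let $0\neq g\in L(tD)\otimes K$. Write $g=\sum_kc_kv^k$ on $\{|v|=1\}$. Every $k$ for which $|c_k|$ is maximal satisfies
\[
t\,a(x)\leq k\leq t\,(a(x)+b).
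\]
\end{lemma}

\begin{proof}
Let $k_1\leq k_2$ be the extreme such indices. Near $x$ we have $\phi_g=\min_k(-\log|c_k|-k\log|v|)$. So on $\Gamma_x$ we have $\Delta\phi_g(x^+)=-k_1$ and $\Delta\phi_g(x^-)=k_2$.

The divisor $\Delta\eta_x$ is a multiple of $x^+-x^-$, and $\phi_g(x^+)=\phi_g(x^-)$. Green's identity on $\Gamma_x$ therefore gives $\sum\eta_x\Delta\phi_g=\sum\phi_g\Delta\eta_x=0$. The same holds with $1-\eta_x$ in place of $\eta_x$. These identities read
\[
k_1=\sum_{y\neq x^\pm}\eta_x(y)\Delta\phi_g(y),\qquad
k_2=-\sum_{y\neq x^\pm}\big(1-\eta_x(y)\big)\Delta\phi_g(y).
\]
Now use $\Delta\phi_g(y)\geq-t(\tau_*D)(y)$ and $0\leq\eta_x\leq1$.
\end{proof}

\subsection{Prescribing the Shear}

\begin{lemma}\label{lem:dense}
Under the hypotheses of Theorem~\ref{thm:cone}, the numbers $a(x)+c$, with $x$ admissible and $c\in\ZZ$, are dense in $\RR$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be obtained from $\Gamma$ by removing leaves repeatedly. For $x\in\Gamma_0$, the function $\eta_x$ is constant on each tree that was removed. We may therefore replace $\tau_*D$ by its retraction to $\Gamma_0$.

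If $\beta=1$, regard the circle $\Gamma_0$ as a graph with one vertex. In case (2), take this vertex to be the support of the retracted divisor. If $\beta\geq2$, take as vertices the points of valence at least three. There are then at most $3\beta-3$ edges.

For an edge $e$, let $\ell_e$ be its length, and let $R_e\in[0,\infty]$ be the effective resistance between its endpoints in $\Gamma_0\setminus e$. Foster's theorem \cite{Fos49} states that
\[
\sum_e\frac{\ell_e}{\ell_e+R_e}=\beta.
\]
By our hypotheses, some edge $e$ satisfies $b\ell_eI\geq1$, where $I=1/(\ell_e+R_e)$. In particular, $e$ does not disconnect $\Gamma_0$.

Parametrize $e$ by arc length as $x(t)$ for $0<t<\ell_e$. The points $x(t)$ are admissible for a dense set of $t$. The function $\eta_{x(t)}$ is the potential of a current of strength $I$, so
\[
\eta_{x(t)}(x(t'))=
\begin{cases}
I(t-t') & t'<t,\\
1+I(t-t') & t'>t.
\end{cases}
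\]
Off the open edge $e$, it equals $It$ plus a function independent of $t$. In both cases (1) and (2), the retracted divisor has integer coefficients on the open edge $e$. Hence
\[
a(x(t))\equiv a_0-bIt \pmod{\ZZ}
\]
for a constant $a_0$. Since $bI\ell_e\geq1$, these values are dense modulo $\ZZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Put $m=\mu_r(W_n(B,D))$, and assume $W_n(B,D)\ne0$. Choose an admissible $x$ and an integer $c$ with $\alpha=a(x)+c>0$. Put $u=wv^c$. Choose $\xi_1,\dots,\xi_r\in K$ of absolute value one with distinct residues. By $(*)$, some nonzero $F=\sum_jg_jw^j\in W_n(B,D)\otimes K$ has multiplicity at least $m$ at the points $(u,v)=(1,\xi_i)$.

Expand $F=\sum_jg_jv^{-cj}u^j$ on $\{|v|=1\}$, and scale it so that its largest coefficient has absolute value one. Its reduction $f$ is a nonzero Laurent polynomial over the residue field. The Taylor coefficients of $F$ at $(1,\xi_i)$ reduce to those of $f$. So $f$ has multiplicity at least $m$ at $r$ distinct points of the line $u=1$ in the torus.

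If $u^jv^k$ occurs in $f$, then the coefficient of $v^{k+cj}$ in $g_j$ has maximal absolute value. Lemma~\ref{lem:support} with $t=n-j$ gives
\[
\alpha(n-j)\leq k+cn\leq(\alpha+b)(n-j).
\]
By Lemma~\ref{lem:torus}, $m\leq n\max\{\kappa/r,b/\kappa\}$ with $\kappa=\alpha+b$. Since $\sqrt{br}\geq b$, Lemma~\ref{lem:dense} lets us take $\kappa$ arbitrarily close to $\sqrt{br}$. Both terms in the maximum then tend to $\sqrt{b/r}$.
\end{proof}

\section{Valuations That Behave Like Curves}\label{sec:valuations}

We now construct the valuations that replace members of $|H|$. Both of the following lemmas differentiate a family of curves. Recall that a tangent vector to the Hilbert scheme at a curve $C$ is a section of $\cO_C(C)$. It is given locally by the derivative of the equation of the family.

\subsection{Differentiating Families of Curves}

\begin{lemma}\label{lem:point}
Let $o\in X$ be very general. Then $H\cdot C\geq\mult_oC$ for every curve $C$. If $(X,H)$ is not covered by curves of degree one, then moreover $H\cdot C\geq\frac32\mult_oC$ when $h\geq3$, and $H\cdot C\geq2\mult_oC$ when $h\geq4$.
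\end{lemma}

\begin{proof}
We may assume that $C$ is integral. Put $m=\mult_oC$. The claims are clear for $m\leq1$, so let $m\geq2$.

We recall Xu's inequality $C^2\geq m^2-m+1$; see \cite{Xu95,KSS09}. As $o$ is very general, $(C,o)$ belongs to an irreducible family that dominates $X$ and consists of integral curves with a marked point of multiplicity at least $m$. An integral curve has finitely many singular points, so the curves themselves move in at least two dimensions. At a general member we obtain a two-dimensional space of sections of $\cO_C(C)$. Each is represented at the marked point by a function of order at least $m-1$. Some nonzero section in this space also vanishes at a second point, so $C^2\geq m(m-1)+1$.

The Hodge index theorem now gives $(H\cdot C)^2\geq h(m^2-m+1)$. The three claims follow from the integrality of $H\cdot C$ and the inequalities
\[
m^2-m+1>(m-1)^2,\qquad 3(m^2-m+1)\geq\tfrac94m^2,\qquad 4(m^2-m+1)>(2m-1)^2.\qedhere
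\]
\end{proof}

Let $G$ be a smooth integral curve on a smooth projective surface $S$, and let $n\geq1$ be an integer. For $P\in G$, choose local coordinates $\xi,\eta$ with $G=\{\eta=0\}$. Let $\val_{P,n}$ be the monomial valuation with weights $1$ on $\xi$ and $n$ on $\eta$. It does not depend on the choice of coordinates. For $n=1$ it is the multiplicity at $P$.

\begin{lemma}\label{lem:EL}
Let $A$ be a nef divisor on $S$ with integer coefficients such that $A\cdot G\geq n$ and $A^2\geq n$. Then, for all but countably many $P\in G$, every curve $C\subset S$ satisfies $\val_{P,n}(C)\leq A\cdot C$.
\end{lemma}

\begin{proof}
The inequality holds for $C=G$, and both sides are additive. So we consider only integral curves $C\neq G$. Suppose that it fails for uncountably many $P$. The Hilbert scheme has countably many components. Hence there is a family $(C_t,P_t)$ over a smooth curve, with $t\mapsto P_t$ nonconstant, such that
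\[
A\cdot C_t=d,\qquad \val_{P_t,n}(C_t)\geq d+1
\]
for a fixed integer $d\geq0$. Since $P_t$ lies in the finite set $C_t\cap G$, the family $C_t$ is nonconstant. Its derivative at a general parameter $t_0$ is therefore a nonzero section $\sigma$ of $\cO_C(C)$, where $C=C_{t_0}$.

Take coordinates at $P_{t_0}$ as above, and write $P_t=(\xi(t),0)$. A local equation of the family has the form
\[
F=\sum_{i+nj\geq d+1}c_{ij}(t)\,(\xi-\xi(t))^i\eta^j.
\]
At $t=t_0$, the functions $F$ and $\partial_tF$ thus have values at least $d+1$ and $d$. The substitution $\eta=\zeta^n$ turns these values into multiplicities, and multiplies the local intersection number by $n$. So $\sigma$ vanishes at $P_{t_0}$ with length at least $d(d+1)/n$, and $nC^2\geq d(d+1)$. By the Hodge index theorem,
\[
d^2\geq A^2\,C^2\geq d(d+1).
\]
Hence $d=0$. But $A\cdot C=0$ and $A^2>0$ force $C^2<0$, a contradiction.
\end{proof}

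\subsection{Chains of Infinitely Near Points}

A \emph{chain} is a sequence of point blow-ups $S\to X$, starting at a point $o$, in which each later center lies on the most recent exceptional curve. Let $G\subset S$ be the last exceptional curve and let $\val$ be the order of vanishing along $G$. This valuation extends to $\widehat\cO_{X,o}$.

A \emph{curvette} is the image of a smooth germ that meets $G$ transversally at a general point. Its multiplicities $m_1,\dots,m_k$ at the centers form the \emph{multiplicity sequence} of the chain. Let $E_i$ be the total transforms of the exceptional curves, and put $Z=\sum m_iE_i$. The proximity equalities and Noether's formula give the following facts \cite[Ch.~3--4]{Cas00}.
\begin{itemize}
\item We have $Z\cdot G=-1$, and $Z$ is orthogonal to the other exceptional curves.
\item For a curve or germ $C$, the value $\val(C)$ equals $\sum m_i\mult_i(C)$, where $\mult_i(C)$ is the multiplicity of the strict transform at the $i$-th center. Thus $\val(C)=Z\cdot\widetilde C$ for a curve $C\subset X$, and a curvette has value $\sum m_i^2$.
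\end{itemize}
Call the chain \emph{bounded by $H$} if $\val(C)\leq H\cdot C$ for every curve $C\subset X$. In that case $H-Z$ is nef, and its square is $h-\sum m_i^2$.

\begin{lemma}\label{lem:extend}
A chain bounded by $H$ can be extended to a chain bounded by $H$ with $\sum m_i^2=h$, whose multiplicity sequence is obtained by appending ones.
\end{lemma}

\begin{proof}
If $\sum m_i^2<h$, then Lemma~\ref{lem:EL} applies to $A=H-Z$ with $n=1$. Choose $P\in G$ as in that lemma, lying on no other exceptional curve. Blowing up $P$ appends a $1$ to the multiplicity sequence. The new valuation of a curve $C\subset X$ is
\[
\val(C)+\mult_P\widetilde C\leq\val(C)+(H-Z)\cdot\widetilde C=H\cdot C.
\]
Repeat until $\sum m_i^2=h$.
\end{proof}

\begin{proposition}\label{prop:valuations}
In each case below there are a point $o\in X$, formal coordinates $x,y$ at $o$, and a divisorial valuation $\val$ centered at $o$ with the stated properties.
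\begin{enumerate}
\item Let $(p,q)=(1,h)$. Alternatively, suppose that $(X,H)$ is not covered by curves of degree one, and let $(p,q)=(3,4),(1,1),(4,5),(2,3)$ for $h=3,4,5,6$, respectively. Then
\[
\val(x)\geq p,\qquad \val(y)\geq q,\qquad \val(C)\leq\sqrt{pq/h}\;H\cdot C\ \text{ for all curves $C$}.
\]
\item Suppose that $h\geq7$ and that $(X,H)$ is not covered by curves of degree one. Then
\[
\val(x)\geq2,\qquad \val(y)\geq3,\qquad \val(y^2-x^3)\geq h,\qquad \val(C)\leq H\cdot C\ \text{ for all curves $C$}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take $o$ very general. By Lemma~\ref{lem:point}, the blow-up of $o$ is a chain bounded by $H$. Lemma~\ref{lem:extend} extends it to a chain whose multiplicity sequence consists of $h$ ones. A curvette is then smooth, and taking its equation as $y$ gives the case $(p,q)=(1,h)$.

From now on $(X,H)$ is not covered by curves of degree one. For $h=4$, Lemma~\ref{lem:point} shows that $\val=\mult_o$ works. In the other cases, let $G$ be the exceptional curve over $o$ and put $A=aH-nG$, where
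\[
(a,n)=(2,3)\ \text{ if } h=3,\qquad (a,n)=(2,4)\ \text{ if } h=5,\qquad (a,n)=(1,2)\ \text{ if } h\geq6.
\]
By Lemma~\ref{lem:point}, $A$ is nef. We have $A\cdot G=n$ and $A^2=a^2h-n^2\geq n$. Choose $P\in G$ as in Lemma~\ref{lem:EL}, and choose coordinates at $o$ so that $P$ is the direction of $\{y=0\}$. Then $\val=\val_{P,n}$ is monomial in $x,y$ with weights $(n,n+1)$, and
\[
\val(C)=n\mult_oC+\val_{P,n}(\widetilde C)\leq aH\cdot C.
\]
For $h=3,5,6$ we have $a^2h=n(n+1)$, so this finishes (1).

Let $h\geq7$. The monomial valuation with weights $(2,3)$ belongs to a chain with multiplicity sequence $(2,1,1)$, which we have just shown to be bounded by $H$. Extend it by Lemma~\ref{lem:extend}. A curvette of the new chain is a branch of multiplicity two that becomes smooth after one blow-up. It is therefore an ordinary cusp, and has equation $y^2-x^3$ in suitable new formal coordinates. Its value is $\sum m_i^2=h$. Finally, $\val(x)\geq m_1=2$, and $\val(y)\geq m_1+m_2=3$ because $\{y=0\}$ is tangent to the cusp.
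\end{proof}

\section{Proofs of Main Results}\label{sec:proofs}

Fix an elliptic curve
\[
Y:\quad y^2=x^3+a_4x+a_6
\]
over $\KK$ whose $j$-invariant is not an algebraic integer, and let $\infty$ be its point at infinity. Some non-archimedean absolute value on $\KK$ has $|j|>1$, so $Y$ has a reduction with one loop. By Theorem~\ref{thm:cone}(2),
\begin{equation}\label{eq:elliptic}
\mu_r\big(W_n(Y,b\infty)\big)\leq n\sqrt{b/r}\qquad\text{for real $n\geq0$, $b\geq1$ and integers $r\geq b$.}
\end{equation}

In the next two propositions, $R=\KK[[s]]$ and $K=\KK((s))$ again. We trivialize $H$ on an affine neighborhood $S$ of $o$, so that
\[
V=H^0(X,dH)\subset\cO(S)\subset\KK[[x,y]].
\]
Every nonzero element of $V\otimes K$ has a scalar multiple of the form
\begin{equation}\label{eq:F}
F=f_0+sf_1+s^2f_2+\cdots\in\KK[[s,x,y]],\qquad f_i\in V,\quad f_0\neq0.
\end{equation}

\subsection{Smoothing the Cusp}

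\begin{proposition}\label{prop:cusp}
If $h\geq7$ and there is a valuation as in Proposition~\ref{prop:valuations}(2), then $(X,H)$ is maximal at every $r\geq h$.
\end{proposition}

\begin{proof}
Consider the smooth $R$-algebra
\[
A=R[x',y',w]\big/\big(y'^2-x'^3-a_4x'-a_6-s^{h-6}w\big).
\]
Since $h>6$, its special fiber is $(Y\setminus\{\infty\})\times\AA^1$. Define $\varphi:\KK[[s,x,y]]\to\widehat A$ by $s\mapsto s$, $x\mapsto s^2x'$ and $y\mapsto s^3y'$. The element
\[
z=y^2-x^3-a_4s^4x-a_6s^6
\]
is sent to $s^hw$. By Weierstrass division, $\KK[[s,x,y]]$ is free over $\KK[[s,x,z]]$ with basis $1,y$. So $F$ as in \eqref{eq:F} has a unique expansion
\[
F=\sum c_{iklj}\,s^ix^ky^lz^j,\qquad l\in\{0,1\}.
\]
Give the term indexed by $(i,k,l,j)$ the weight $i+2k+3l+hj$. Let $\omega$ be the least weight of a nonzero term.

Setting $s=0$ gives $f_0=\sum c_{0klj}\,x^ky^l(y^2-x^3)^j$. Each nonzero term of this series has value at least $\omega$ under $\val$. Since $f_0$ is a nonzero section of $dH$, we conclude that
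\[
\omega\leq\val(f_0)\leq dh.
\]

Now $s^{-\omega}\varphi(F)$ lies in $\widehat A$, and it reduces to
\[
\sum_{i+2k+3l+hj=\omega}c_{iklj}\,x'^ky'^lw^j.
\]
In this sum $(k,l,j)$ determines $i$, and the functions $x'^ky'^lw^j$ with $l\in\{0,1\}$ are linearly independent on the special fiber. So the reduction is nonzero. The function $x'^ky'^l$ has a pole of order $2k+3l\leq h(d-j)$ at $\infty$, so the reduction lies in $W_d(Y,h\infty)$. Lemma~\ref{lem:reduction} and \eqref{eq:elliptic} give
\[
\mu_r(V)\leq\mu_r\big(W_d(Y,h\infty)\big)\leq d\sqrt{h/r}
\]
for $r\geq h$. Apply Lemma~\ref{lem:nef}.
\end{proof}

\subsection{Monomial Valuations}

\begin{proposition}\label{prop:monomial}
If there is a valuation as in Proposition~\ref{prop:valuations}(1), then $(X,H)$ is maximal at every
\[
r\geq\frac{\max\{3p,2q\}^2}{pq}.
\]
\end{proposition}

\begin{proof}
Put $\ell=d\sqrt{hpq}$, and give $s,x,y$ the weights $1,p,q$. Let $\mathsf P_\ell\subset\KK[x,y]$ be the space of polynomials of weighted degree at most $\ell$.

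For $F$ as in \eqref{eq:F}, the least weight $\omega$ of a monomial of $F$ satisfies $\omega\leq\val(f_0)\leq\ell$. Thus $s^{-\omega}F(s,s^px,s^qy)$ reduces modulo $s$ to a nonzero element of $\mathsf P_\ell$. Lemma~\ref{lem:reduction}, with $A=R[x,y]$, gives $\mu_r(V)\leq\mu_r(\mathsf P_\ell)$.

The polynomial $z=y^2-x^3-a_4x-a_6$ has weighted degree $\delta=\max\{3p,2q\}$. Put $b=\delta^2/(pq)$ and $n=\ell/\delta$. If $0\ne f\in\mathsf P_\ell$ and $f=z^jg$ with $z\nmid g$, then $g$ has weighted degree at most $(n-j)\delta$. On $Y$, the functions $x$ and $y$ have poles of orders $2\leq\delta/q$ and $3\leq\delta/p$. So the pole order of a monomial is at most $\delta/(pq)$ times its weight, and $g|_Y\in L((n-j)b\infty)$. By Lemma~\ref{lem:normal} and \eqref{eq:elliptic}, for $r\geq b$ we have
\[
\mu_r(\mathsf P_\ell)\leq\mu_r\big(W_n(Y,b\infty)\big)\leq n\sqrt{b/r}=d\sqrt{h/r}.
\]
Apply Lemma~\ref{lem:nef}.
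\end{proof}

\subsection{Completing the Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Propositions~\ref{prop:valuations}(1) and~\ref{prop:monomial} with $(p,q)=(1,h)$. The threshold $\max\{3,2h\}^2/h$ is $9$ for $h=1$ and $4h$ for $h\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $h\geq7$, combine Propositions~\ref{prop:valuations}(2) and~\ref{prop:cusp}. For $h=3,4,5,6$, Propositions~\ref{prop:valuations}(1) and~\ref{prop:monomial} give the thresholds $27/4$, $9$, $36/5$ and $6$. The cases $h=1,2$ are part of Theorem~\ref{thm:B}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose a rational function $z$ on $X$ with $\dv(z)=B-B'$, where $B$ is not a component of $B'$. Put $D=B'|_B$, a divisor of degree $b=\nu^2h$. Identify $H^0(X,n\nu H)$ with $L(nB')\subset\cO_{X,B}$. If $0\ne f\in L(nB')$ has order $j$ along $B$, then
\[
\dv(f/z^j)+(n-j)B'=\dv(f)+nB'-jB
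\]
is effective and does not contain $B$. So $(f/z^j)|_B$ is a nonzero element of $L((n-j)D)$, which forces $j\leq n$. By Lemma~\ref{lem:normal} and Theorem~\ref{thm:cone}(1),
\[
\mu_r\big(H^0(X,n\nu H)\big)\leq\mu_r\big(W_n(B,D)\big)\leq n\nu\sqrt{h/r}
\]
for $r\geq b$. Apply Lemma~\ref{lem:nef}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Suppose that $(X,H)$ is not maximal at some $r\geq\nu^2h$, and that we are not in case (1). Theorem~\ref{thm:B} rules out $\nu\geq3$, and also $\nu=2$ with $h\geq2$. When $h\leq2$ it gives $r\leq8$. The remaining pairs $(\nu,h)$ with $h\leq2$ have $\nu^2h\leq4$, so they fall under case (1). Hence $\nu=1$ and $h\geq3$, and Theorem~\ref{thm:B} gives $r<4h$. By Theorem~\ref{thm:A}, the pair $(X,H)$ is covered by curves of degree one. By Theorem~\ref{thm:C}, every reduction of $B$ has no loops.

Next, $r\neq h$. Indeed, place $h$ distinct points on $B$. The strict transform of $B$ is integral of square zero, hence nef. Intersecting with it shows that a section of $dH$ with multiplicity at least $m$ at these points has $m\leq d$. By $(*)$ and Lemma~\ref{lem:nef}, the pair $(X,H)$ is maximal at $h$.

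It remains to identify $X$. A curve of degree one is integral because $H$ is ample. Let $T$ be a complete integral curve in the Hilbert scheme parametrizing such curves $C$. They move, so $C^2\geq0$, and the Hodge index theorem gives $hC^2\leq1$. Thus $C^2=0$, and distinct members are disjoint. The universal curve over $T$ therefore maps bijectively onto $X$, and so isomorphically by Zariski's main theorem. We obtain a flat morphism $X\to T$ with integral fibers of degree one. The curve $T$ is smooth because $X$ is, and $B$ is a section because $B\cdot C=1$.

Suppose the fibers had positive genus. The fibration is relatively minimal, so $K_{X/T}$ would be nef. This is Arakelov's theorem \cite{Ara71} in genus at least two, and follows from the canonical bundle formula \cite[\S~V.12]{BHPV04} in genus one. Adjunction would then give $h=B^2=-K_{X/T}\cdot B\leq0$, which is false. So every fiber is $\PP^1$, and we are in case (2).
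\end{proof}

\begin{remark}
The two open cases are the ones in which the cusp is unavailable. Its multiplicity sequence begins with $(2,1,1)$, which requires degree at least $6$. Also, its valuation is at least $2$ on every curve through its center, so it cannot be bounded by $H$ when curves of degree one cover $X$. In these cases Theorem~\ref{thm:C} takes the required loop from a reduction of $B$. When $B$ has no such reduction, we do not know a substitute.
\end{remark}

\end{document}
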